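\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xcolor,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Feg}{Feg}
\DeclareMathOperator{\Deg}{Deg}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
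\newcommand{\cW}{\mathcal{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\hypothesis}[1]{\begin{center}\fcolorbox{black}{black!10}{\parbox{0.8\textwidth}{\textbf{Hypothesis.} \emph{#1}}}\end{center}}

\title{Fomin--Kirillov algebras and degrees of unipotent characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every two-sided cell of a Weyl group a finite bigraded Hopf algebra in the modular category of the cell. The degrees of the unipotent characters of the corresponding family are obtained by applying the crossed $S$-matrix to its Euler characteristic. We determine this Hopf algebra for all cuspidal families. For the big families of $G_2$, $F_4$ and $E_8$, it is the Fomin--Kirillov algebra of $\fS_3$, $\fS_4$ and $\fS_5$ respectively. In particular, we show that the Nichols algebra of the transpositions of $\fS_5$ has dimension $8294400$ without computing in this algebra beyond degree two.
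\end{abstract}

\maketitle

A family of unipotent characters of a finite group of Lie type $G^F$ carries three kinds of numerical data: a Fourier matrix, eigenvalues of the Frobenius, and degrees \cite{Lus84}. The first two have a categorical meaning. Lusztig \cite{Lus15} turned the character sheaves of the family into a modular category $\cA$, as Bezrukavnikov, Finkelberg and Ostrik \cite{BFO12} had done in characteristic zero. For groups with automorphism, Deshpande \cite{Des} proposed crossed $S$-matrices in the role of Fourier matrices, and Lacabanne \cite{Lac19} realized in this way those of the twisted dihedral groups and of ${}^2F_4$. The degrees, however, cannot be read from $\cA$, since many families with different degrees share the same category.

This article shows that the missing structure is a Hopf algebra $\Lambda$ in $\cA$. The characters $\rho_M$ of the family are indexed by the columns $M$ of the crossed $S$-matrix, each column defines a character $s_M$ of the twisted fusion algebra, and we prove in Theorem \ref{thm:degrees} that
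\[
 \rho_M(1)=\frac{\dim M}{\sqrt{\dim\cA}}\cdot\frac{|G^F|}{q^N\,s_M([\Lambda])}.
\]
Here $[\Lambda]$ is the Euler characteristic of $\Lambda$ with its action of $F$, and the integer $N$ depends only on the family.

The Hopf algebras obtained in this way include well-known objects from another subject. Fomin and Kirillov \cite{FK} introduced algebras $\mathcal{E}_m$ for the purposes of Schubert calculus. For $m=3,4,5$ they are Nichols algebras over $\fS_m$, of dimensions $12$, $576$ and $8294400$ \cite{MS,Gra}, and they were recently shown to be infinite dimensional for $m\geq6$ \cite{AAHLRV}. We prove in Theorem \ref{thm:FK} that these three Nichols algebras are the Hopf algebras of the big families of $G_2$, $F_4$ and $E_8$. The proof derives their Hilbert series from unipotent degrees. To our knowledge, even the finiteness of the dimension for $m=5$ has so far rested on computer calculations. The other cuspidal families give positive parts of small quantum groups of type $A$, a Nichols algebra of Heckenberger and Vendramin, and an exterior algebra.

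Our construction imitates that of the dual Steenrod algebra, as presented by Adams \cite{Ada}. Two earlier lines of work are related to the result. Bonnaf\'e and Rouquier \cite{BR} and Lacabanne \cite{Lac18} obtained Fourier matrices of complex reflection groups from Drinfeld doubles of Taft algebras and of quantum Borel algebras. Chang \cite{Cha} related the three Nichols algebras above to prehomogeneous vector spaces, by means of Hurwitz spaces. We only treat Weyl groups, and the degree formula is proved for Frobenius endomorphisms, which leaves out the Suzuki and Ree groups.

The plan is the following. Section \ref{sec:reminders} recalls the category $\cA$ and its crossed $S$-matrix. In Section \ref{sec:hopf} we prove a K\"unneth formula for the convolution of character sheaves and construct $\Lambda$. Section \ref{sec:degrees} contains the degree formula. In Section \ref{sec:nichols} we determine $\Lambda$ for the cuspidal families, and we show that it is a Nichols algebra for all families but at most eight.

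\section{Truncated convolution and crossed $S$-matrices}
\label{sec:reminders}

\subsection{Notations}

Let $G$ be a simple adjoint group over $\overline{\mathbb{F}}_p$, of rank $r$, with Weyl group $W$ and flag variety $\mathcal{B}$. We set $\nu=\dim\mathcal{B}$, denote by $d_1,\dots,d_r$ the degrees of $W$, and identify $\overline{\Q}_\ell$ with $\C$. We follow \cite{EGNO} for fusion categories and \cite{BBD} for weights.

Let $\cD$ be the bounded derived category of mixed complexes on $G$ equivariant under conjugation, for a split structure over a finite field which we enlarge when needed. The convolution $X*Y$ is the direct image with compact support of $X\boxtimes Y$ under the multiplication. It makes $\cD$ a braided monoidal category, whose unit $\delta$ is the skyscraper sheaf at $1$. We write $\DD$ for Verdier duality and $\iota$ for the inversion of $G$.

For $z\in W$, let $\mathrm{IC}_z$ be the intersection complex of the corresponding orbit closure in $\mathcal{B}^2$, starting in degree $0$. Pulling it back along $(B,g)\mapsto(B,gBg^{-1})$ and pushing it to $G$ gives a semisimple complex $C_z$. The simple perverse constituents of the $C_z$ are the unipotent character sheaves. Each of them belongs to a two-sided cell, the smallest one containing an element $z$ such that the sheaf occurs in $C_z$ \cite[1.5]{Lus15}. In the order $\preceq$ used here, the longest element is minimal. The functors $\DD$ and $\iota^*$ preserve the cell of a character sheaf, since $C_z$ is self-dual up to shift and $\iota^*C_z=C_{z^{-1}}$.

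\hypothesis{We fix a two-sided cell $\bc$, on which the $a$-function has value $a$. We set $n=2a+r$ and $N=\nu+r+a$.}

Let $\cD^{\preceq}$ (resp. $\cD^{\prec}$) be the subcategory of complexes whose perverse constituents are unipotent character sheaves in cells $\preceq\bc$ (resp. $\prec\bc$). We \emph{shift the perverse $t$-structure by $n$}: the heart consists of the complexes $P[n]$ with $P$ perverse, and $H^j$ and $\tau_{\leq j}$ refer to this $t$-structure. The weights of an object of the heart are its weights as a complex, and $\cW_w$ denotes the weight filtration.

\subsection{The modular category of a cell}

Let $\cA$ be the category of finite direct sums of the complexes $P[n]$, where $P$ is a character sheaf in the cell $\bc$. We give its objects mixed structures of weight $0$ when needed. Changing this structure tensors each isotypic component by a Frobenius module of weight $0$, which does not affect the constructions below. A pure object of the heart of $\cD^\preceq$ is geometrically semisimple, so it is canonically the sum of an object of $\cA$ and of an object of $\cD^\prec$. For $X,Y\in\cA$, the truncated convolution $X\otimes Y$ is the component in $\cA$ of $\gr_0H^0(X*Y)$.

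\begin{theorem}[{Lusztig \cite[Section 4, Theorems 9.5 and 9.8]{Lus15}}]
\label{thm:lusztig}
\leavevmode
\begin{enumerate}
\item The category $\cD^\preceq$ is stable under convolution, and $\cD^\prec$ is an ideal in it. If $X$ and $Y$ are in the heart of $\cD^\preceq$, then $H^j(X*Y)\in\cD^\prec$ for $j>0$.
\item With the constraints induced by those of $\cD$, the category $(\cA,\otimes)$ is braided equivalent to the Drinfeld center of the asymptotic Hecke category $\mathcal{J}$ of $\bc$. The forgetful functor $\cA\to\mathcal{J}$ is adjoint to truncated induction.
\end{enumerate}
\end{theorem}

Let $\Gamma$ be the finite group attached to the family by Lusztig. By \cite{BFO09}, it follows that $\cA$ is braided equivalent to the category of modules over the Drinfeld double $D(\Gamma)$, unless $\bc$ is one of the three exceptional cells of $E_7$ and $E_8$. For these, $\cA$ is the twisted double of $\Z/2\Z$ \cite{Ost}: it has four simple objects, all invertible, with self-braidings $1$, $1$ and $\pm\sqrt{-1}$. In all cases we endow $\cA$ with its positive spherical structure.

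We denote by $E$ the unit object of $\cA$. It is a shifted character sheaf and must not be confused with $\delta$. We give it the unique structure of weight $0$ for which $E\otimes E\to E$ commutes with the Frobenius.

The group $W$ acts on the Grothendieck--Springer complex $C_1$, and the invariants form the constant sheaf. For $\phi\in\Irr(W)$ set $K_\phi=\Hom_W(\phi,C_1)$. This is a shift of a self-dual character sheaf, and its stalk at $1$ is $\Hom_W(\phi,H^*(\mathcal{B}))$. The $\phi$ for which it belongs to $\bc$ form a family $\cF$ of $\Irr(W)$. For $\phi\in\cF$, the complex
\[
 A_\phi=K_\phi[2N](N)
\]
is a simple object of $\cA$, of weight $0$.

\begin{lemma}
\label{lem:stalk}
Let $P$ be a unipotent character sheaf, in a cell with $a$-value $a'$.
\begin{enumerate}
\item The stalk of $P$ at $1$ lies in degrees $\leq-2a'-r$, and its costalk in degrees $\geq2a'+r$.
\item Both vanish unless $P$ is a shift of some $K_\phi$.
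\item The objects $A_\phi$ have twist $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[1.7(b)]{Lus15}, there is $z$ in the cell of $P$ such that $P[-a'-\dim G-l(z)]$ is a direct summand of $C_z$. By property P1 of \cite[Chapters 14 and 15]{Lus03}, the stalks of $\mathrm{IC}_z$ on the diagonal lie in degrees $\leq l(z)-a'$. The stalk of $C_z$ at $1$ is the cohomology of the diagonal with coefficients in $\mathrm{IC}_z$, so it lies in degrees $\leq2\nu+l(z)-a'$. This gives (1) for the stalk, and the costalk follows by duality.

If the stalk is non-zero, there is a non-zero geometric morphism from $P$ to a shift of $\delta$. Now $\delta$ is a direct summand of the Springer sheaf, which is parabolically induced from a maximal torus. By adjunction, the parabolic restriction of $P$ to this torus is non-zero, and (2) follows from \cite[Theorems 4.4 and 6.9]{LusCS}.

Summing the formula \cite[1.7(a)]{Lus15} over the Duflo involutions of $\bc$ and comparing with \cite[1.5(a)]{Lus15} for $z=1$, we see that $A_\phi$ occurs in the truncated induction of the unit of $\mathcal{J}$. By Theorem \ref{thm:lusztig}(2), it occurs in the object of the center induced from the unit, on which the twist is trivial.
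\end{proof}

\subsection{Crossed $S$-matrix}
\label{sec:crossed}

Let $F$ be the Frobenius endomorphism of an $\mathbb{F}_q$-structure on $G$, split or not, which stabilizes $\bc$. We may assume that the Frobenius defining $\cD$ is a power of $F$. Then $F^*$ is a braided autoequivalence of $\cD$ and of $\cA$.

The twisted fusion algebra $\mathsf{K}$ is spanned by the classes of pairs $(X,\varphi)$, with $X\in\cA$ and $\varphi\colon F^*X\xrightarrow{\sim}X$. These classes are additive in exact sequences and satisfy $[X,c\varphi]=c[X,\varphi]$ for $c\in\C^*$. For each $F$-stable simple object $A$ we choose $\varphi_A$ of weight $0$, and we obtain a basis $([A])_A$ of $\mathsf{K}$. Let $\tau$ be the linear form on $\mathsf{K}$ with $\tau(1)=1$ and $\tau([A])=0$ for $A\neq E$.

Let $\cM$ be the invertible $\cA$-module category attached to $F^*$, with its positive normalized trace. Let $\tilde S$ be the crossed $S$-matrix \cite{Des,Lac19} divided by $\sqrt{\dim\cA}$. Its rows are indexed by the $F$-stable simple objects of $\cA$ and its columns by $\Irr(\cM)$. Set $\sigma_M=\dim M/\sqrt{\dim\cA}$. By \cite[Theorems 2.9 and 2.12]{Des}, the matrix $\tilde S$ is unitary, and the characters and primitive idempotents of $\mathsf{K}$ are
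\[
 s_M([A])=\frac{\tilde S_{A,M}}{\sigma_M}
 \qquad\text{and}\qquad
 e_M=\sigma_M\sum_A\overline{\tilde S_{A,M}}\,[A].
\]
In particular $\tau(e_M)=\sigma_M^2$.

\begin{remark}
In \cite{Des}, the $\varphi_A$ are normalized by a tensor isomorphism between a power of $F^*$ and the identity. Such an isomorphism assigns a weight to each simple object, and these weights add under tensor products. As there are finitely many simple objects, all the weights are $0$. The two normalizations therefore differ by scalars of modulus $1$.
\end{remark}

\section{A Hopf algebra associated to a two-sided cell}
\label{sec:hopf}

Truncated convolution keeps a single piece of $X*Y$. We now show that, modulo lower cells, all the other pieces are determined by those of $E*E$.

\subsection{Cohomology of a convolution}

The objects $X\in\cD$ such that $X*\cD^\prec\subset\cD^\prec$ form a monoidal triangulated subcategory containing $\delta$ and $\cD^\preceq$. Its Verdier quotient $\overline{\cD}$ by $\cD^\prec$ is braided monoidal. The full subcategory $\cT=\cD^\preceq/\cD^\prec$ inherits a $t$-structure, whose heart is the Serre quotient of the hearts. The weight filtration descends to this heart, and its graded pieces give objects of $\cA$.

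We say that $X\in\cT$ is \emph{of type} $(j,w)$ if $H^kX=0$ for $k>j$ and $H^jX$ has weights $\leq w$. Every $X\in\cT$ receives a universal morphism $X_{(j,w)}\to X$ from an object of type $(j,w)$. Indeed, one takes the fiber of $\tau_{\leq j}X\to(H^jX/\cW_w)[-j]$.

By Theorem \ref{thm:lusztig}(1), convolution is right $t$-exact on $\cT$, and by Deligne's theorem it does not increase weights. Hence, if $X$ and $Y$ are of types $(j,w)$ and $(j',w')$, then $X*Y$ is of type $(j+j',w+w')$ and
\begin{equation}
\label{eq:top}
 \gr_{w+w'}H^{j+j'}(X*Y)=\gr_wH^jX\otimes\gr_{w'}H^{j'}Y.
\end{equation}

Let $\cA^{\gr}$ be the category of bigraded objects $\bigoplus V_{i,w}$ of $\cA$. We multiply the braiding between $V_{i,w}$ and $V'_{i',w'}$ by $(-1)^{ii'}$. We define a cohomological functor
\[
 \bH\colon\cT\longrightarrow\cA^{\gr},\qquad \bH_{i,w}(X)=\gr_{-w}H^{-i}X.
\]
Applying \eqref{eq:top} to the source of $X_{(j,w)}*Y_{(j',w')}\to X*Y$, we obtain morphisms
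\[
 \kappa\colon\bH(X)\otimes\bH(Y)\longrightarrow\bH(X*Y).
\]
By the universal property, they are natural, associative, and compatible with shifts and with braidings. The sign in $\cA^{\gr}$ is the Koszul sign of the braiding of shifted complexes.

\subsection{The unit}

Let $\mu\colon E*E\to\gr_0H^0(E*E)=E\otimes E\simeq E$ be the canonical morphism in $\cT$.

\begin{lemma}
\label{lem:unit}
There is a morphism $u\colon\delta\to E$ in $\cD$ such that $(E,\mu,u)$ is a commutative algebra in $\overline{\cD}$. For $X\in\cA$, the morphisms $X\to X\otimes E$ and $X\to E\otimes X$ induced by $u$ are inverse to the unit constraints.
\end{lemma}

\begin{proof}
The functor $E*-$ on $\cD$ has the right adjoint $Y\mapsto\DD(\iota^*E*\DD Y)$. Let $C$ be its value at $E$. We have morphisms $\eta\colon\delta\to C$ and $\epsilon\colon E*C\to E$ with $\epsilon\circ(\id*\eta)=\id_E$. The complex $C$ lies in $\cD^\preceq$ and has weights $\geq0$. By Theorem \ref{thm:lusztig}(1), $H^jC\in\cD^\prec$ for $j<0$.

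The $a$-function is at least $a$ on the cells $\preceq\bc$. By Lemma \ref{lem:stalk}(1), the costalk at $1$ of an object of the heart of $\cD^\preceq$ thus lies in degrees $\geq0$. Therefore $\Hom_\cD(\delta,\tau_{>0}C)=0$, and $\eta$ lifts to $\tau_{\leq0}C$. Since taking costalks does not decrease weights, we also have $\Hom_\cD(\delta,H^0C/\cW_0)=0$. The composite $\delta\to\tau_{\leq0}C\to H^0C$ then lifts to the pure object $\cW_0H^0C$. Projecting onto the component $P$ of this object in $\cA$, we obtain $\eta'\colon\delta\to P$.

In $\overline{\cD}$, the morphisms $\tau_{\leq0}C\to H^0C$ and $\cW_0H^0C\to P$ are invertible. Hence $\epsilon$ gives $\epsilon'\colon E*P\to E$ with $\epsilon'\circ(\id*\eta')=\id_E$. As $E*P$ is of type $(0,0)$, the morphism $\epsilon'$ factors through $E\otimes P\simeq P$. In other words $\epsilon'=\mu\circ(\id*g)$ for a morphism $g\colon P\to E$. Then $u=g\circ\eta'$ satisfies $\mu\circ(\id*u)=\id_E$.

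A morphism from a convolution power of $E$ to $E$ is determined by its effect on $\gr_0H^0$. So $\mu$ is associative and commutative, and $u$ is a two-sided unit. Finally, the natural morphism $u_X\colon X\to X\otimes E$ satisfies $u_{X\otimes E}=\id_X\otimes u_E$. It is thus inverse to the unit constraint for $X\otimes E$, hence for $X$. The other side is similar.
\end{proof}

By Lemma \ref{lem:stalk}(2), the existence of $u$ shows that $E$ is one of the $A_\phi$.

\subsection{A K\"unneth formula}

\begin{proposition}
\label{prop:kunneth}
Let $X,L\in\cT$ and let $\alpha\colon E*L\to L$ satisfy $\alpha\circ(u*\id)=\id_L$. Then
\[
 \bH(\id*\alpha)\circ\kappa\colon\bH(X*E)\otimes\bH(L)\longrightarrow\bH(X*L)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
For $Y\in\cA$ set $\Psi(Y)=\bH(X*Y)$. Composing $\kappa$ with the morphism induced by $Y*Z\to Y\otimes Z$, we obtain natural and associative morphisms
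\[
 \gamma_{Y,Z}\colon\Psi(Y)\otimes Z\longrightarrow\Psi(Y\otimes Z).
\]
By naturality, the composite of $\kappa$ with the morphism $\Psi(Y)\to\Psi(Y)\otimes E$ induced by $u$ is $\bH(\id*u)$. Lemma \ref{lem:unit} then shows that $\gamma_{Y,E}$ is given by the unit constraints. So $\Psi$ is a lax module functor over $\cA$. Since $\cA$ is rigid, $\gamma_{Y,Z}$ is invertible. Its inverse is, as usual,
\[
 \Psi(Y\otimes Z)\to\Psi(Y\otimes Z)\otimes Z^*\otimes Z
 \to\Psi(Y\otimes Z\otimes Z^*)\otimes Z\to\Psi(Y)\otimes Z.
\]

Suppose first that $L$ is a pure object of the heart. After a Tate twist it has weight $0$. Then $\alpha$ factors through $E\otimes L$, where it is the unit constraint by Lemma \ref{lem:unit}. The morphism of the statement is therefore $\gamma_{E,L}$. The same holds for shifts of $L$.

In general we argue by induction on the number of non-zero components of $\bH(L)$. Let $j$ be the top degree of $L$ and let $w$ be the top weight of $H^jL$. We have a distinguished triangle $L'\to L\to L''$ with $L'=L_{(j,w-1)}$ and $L''=(\gr_wH^jL)[-j]$. Since $E*L'$ is of type $(j,w-1)$, the universal property gives a lift $\alpha'\colon E*L'\to L'$ of $\alpha$, and shows that $\alpha'\circ(u*\id)=\id$. Complete $(\alpha',\alpha)$ to a morphism of triangles by $\alpha''\colon E*L''\to L''$. Then $\alpha''\circ(u*\id)=\id$, because $H^jL\to H^jL''$ is surjective. The morphisms of the statement for $L'$, $L$ and $L''$ form, up to signs, a morphism of long exact sequences, and the five lemma concludes.
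\end{proof}

We now set
\[
 \Lambda=\bH(E*E).
\]
For $X,Y\in\cA$, two applications of the proposition and the braiding $X*E\simeq E*X$ give a natural isomorphism
\begin{equation}
\label{eq:kunneth}
 \bH(X*Y)\simeq\Lambda\otimes X\otimes Y.
\end{equation}
Being canonical, it commutes with $F^*$.

\subsection{The Hopf structure}

\begin{theorem}
\label{thm:hopf}
The object $\Lambda$ is canonically a Hopf algebra in $\cA^{\gr}$. We have $\Lambda_{i,w}=0$ unless $0\leq i\leq n$ and $w\geq i$, and $\bigoplus_w\Lambda_{0,w}=\Lambda_{0,0}=E$.
\end{theorem}

\begin{proof}
The inequalities $i\geq0$ and $w\geq i$ come from Theorem \ref{thm:lusztig}(1) and from Deligne's theorem. The multiplication of $G$ is an affine morphism, so its direct image with compact support is left $t$-exact for the perverse $t$-structures \cite[4.1.2]{BBD}. This gives $i\leq n$.

The object $L=H^0(E*E)$ is a left $E$-module through $\mu*\id$. The steps of its weight filtration are submodules, and so is the image of $\id*u$, which is a complement to $\cW_{-1}L$. If $\cW_{-1}L\neq0$, we therefore have a non-zero morphism of modules $f\colon E*E\to L''$, with $L''$ pure of negative weight in the heart. But $E*E$ is the free module on $E$, so $f$ is determined by $f\circ(u*\id)\in\Hom(E,L'')=0$. This contradiction shows that $L=E$.

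Each convolution power $E^{*k}$ is an algebra, namely the braided tensor product of $k$ copies of $E$. Since $\kappa$ is associative and braided, $\bH(E^{*k})$ is an algebra in $\cA^{\gr}$, with unit $\bH_{0,0}(E^{*k})=E$. For the same reason, $\kappa\colon\Lambda\otimes\Lambda\to\bH(E^{*4})$ is a morphism of algebras. As $E$ is commutative, $\mu$ is also a morphism of algebras. Hence
\[
 \theta=\bH(\id*\mu*\id)\circ\kappa\colon\Lambda\otimes\Lambda\longrightarrow\bH(E^{*3})
\]
is a morphism of algebras. It is invertible by Proposition \ref{prop:kunneth}, applied to $X=E$ and $L=E*E$. We obtain two morphisms of algebras
\[
 \Delta=\theta^{-1}\circ\bH(\id*u*\id)\colon\Lambda\to\Lambda\otimes\Lambda
 \qquad\text{and}\qquad
 \varepsilon=\bH(\mu)\colon\Lambda\to E.
\]

Under $\theta$, the morphisms $\varepsilon\otimes\id$ and $\id\otimes\varepsilon$ become $\bH(\mu*\id)$ and $\bH(\id*\mu)$, so $\varepsilon$ is a counit. Proposition \ref{prop:kunneth} also identifies $\Lambda^{\otimes3}$ with $\bH(E^{*4})$. Under this identification, both $(\Delta\otimes\id)\Delta$ and $(\id\otimes\Delta)\Delta$ become $\bH(\id*u*u*\id)$. Thus $\Lambda$ is a connected graded bialgebra, and it has an antipode. No choice is involved, because the unit of an algebra is unique.
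\end{proof}

\begin{remark}
For the cell of the longest element, $E$ is a shifted constant sheaf and $\Lambda$ is the homology of $G$. The formula of the next section is then the usual formula for $|G^F|$.
\end{remark}

\section{Degrees of unipotent characters}
\label{sec:degrees}

\hypothesis{In this section $F$ is a Frobenius endomorphism which stabilizes $\bc$, as in Section \ref{sec:crossed}.}

\subsection{Reminders on characteristic functions}

Let $\ch$ be the linear map from $\mathsf{K}$ to the class functions on $G^F$ which sends $[X,\varphi]$ to $q^N$ times the characteristic function of $(X,\varphi)$. For each $F$-stable $\phi\in\cF$ we choose a rational extension of $\phi$ to $W\rtimes\langle F\rangle$, with finite image \cite[3.2]{Lus84}, and we use it to define $\varphi_{A_\phi}$. This extension also defines an almost character $R_\phi$, which is a rational combination of unipotent characters, and a fake degree $\Feg_\phi$, which is a rational polynomial with $\Feg_\phi(q)=R_\phi(1)$.

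We use the following results of Lusztig \cite[Section 25]{LusCS} and Shoji \cite{Sho}. They hold in all characteristics by \cite{Lus12}.

\begin{theorem}[Lusztig, Shoji]
\label{thm:shoji}
The functions $\ch([A])$ form an orthonormal basis of the span of the family $\cU$ of unipotent characters attached to $\cF$. They are orthogonal to the characteristic functions of the character sheaves of the other cells. Moreover $\ch([A_\phi])=R_\phi$.
\end{theorem}

The degree polynomial of $\rho\in\cU$ is $\Deg_\rho=\sum_\phi\langle R_\phi,\rho\rangle\Feg_\phi$, so that $\rho(1)=\Deg_\rho(q)$. There are roots of unity $\zeta_j$, equal to $1$ if $F$ is split, such that $|G^{F^k}|=q^{k\dim G}\prod_j(1-\zeta_j^kq^{-kd_j})$ for all $k\geq1$. We set $\Pi(t)=\prod_j(1-\zeta_jt^{d_j})$.

\subsection{The degree formula}

The canonical isomorphism $F^*E\simeq E$ induces isomorphisms $\varphi\colon F^*\Lambda_{i,w}\to\Lambda_{i,w}$ of weight $-w$. We set
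\[
 \lambda(t)=\sum_{i,w}(-1)^i\,[\Lambda_{i,w},q^{w/2}\varphi]\,t^{w/2}\in\mathsf{K}[t^{1/2}]
 \qquad\text{and}\qquad[\Lambda]=\lambda(q^{-1}).
\]
Note that $\lambda(0)=1$.

\begin{theorem}
\label{thm:degrees}
There is a bijection $M\mapsto\rho_M$ from $\Irr(\cM)$ to $\cU$ such that $\ch([A])=\sum_M\tilde S_{A,M}\,\rho_M$ and
\begin{equation}
\label{eq:degrees}
 t^{\nu-a}\Deg_{\rho_M}(t^{-1})\;s_M(\lambda(t))=\sigma_M\,\Pi(t).
\end{equation}
In particular $\rho_M(1)=\sigma_M|G^F|\big/q^Ns_M([\Lambda])$.
\end{theorem}

\begin{proof}
By the trace formula, the characteristic function of $X*Y$ is the convolution on $G^F$ of the characteristic functions. By \eqref{eq:kunneth}, the equality
\begin{equation}
\label{eq:product}
 \ch(x)*\ch(y)=q^N\ch([\Lambda]xy)\qquad(x,y\in\mathsf{K})
\end{equation}
holds modulo the characteristic functions of the lower cells. Both sides lie in the span of $\cU$, so it holds exactly.

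The functions $f_M=\sigma_M^{-1}\ch(e_M)$ form an orthonormal basis of this span, and $f_M*f_{M'}=0$ for $M\neq M'$. No two of them can then share an irreducible constituent. Hence $f_M=\epsilon_M\rho_M$, where $|\epsilon_M|=1$ and $M\mapsto\rho_M$ is a bijection. By unitarity of $\tilde S$,
\begin{equation}
\label{eq:transition}
 \ch([A])=\sum_M\epsilon_M\tilde S_{A,M}\,\rho_M.
\end{equation}

Define a linear map $\pi\colon\mathsf{K}\to\C[t]$ by $\pi([A_\phi])=t^{\nu-a}\Feg_\phi(t^{-1})$, and by $\pi([A])=0$ for the other $A$. These are polynomials by Lemma \ref{lem:stalk}(1). We extend $\pi$ linearly over $\C[t^{1/2}]$. Since $E$ is some $A_{\phi_0}$, the unit of $\mathsf{K}$ is $\xi[A_{\phi_0}]$ with $|\xi|=1$. We claim that
\begin{equation}
\label{eq:pairing}
 \pi(\lambda(t)x)=\xi^2\,\Pi(t)\,\tau(x)\qquad(x\in\mathsf{K}).
\end{equation}

Let $Y$ be an $F$-stable simple object with a structure of weight $0$, the canonical one if $Y=E$. Apply \eqref{eq:product} to $F^k$, $E$ and $Y$, and evaluate at $1$. By orthonormality, and because $R_{\phi_0}(g^{-1})=\overline{R_{\phi_0}(g)}$, the left side is $\delta_{Y,E}\,\xi^{2k}|G^{F^k}|$. Dividing by $q^{k\dim G}$ and using $2N-\dim G=n$, we find
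\begin{equation}
\label{eq:powers}
 \delta_{Y,E}\,\xi^{2k}\prod_j(1-\zeta_j^kq^{-kd_j})
 =\sum_{i,w}(-1)^i\tr\bigl((q^n\varphi)^k,(\Lambda_{i,w}\otimes Y)_1\bigr)
\end{equation}
for all $k\geq1$. Here the index $1$ denotes the stalk at $1$, which lies in even degrees. Both sides are signed sums of $k$-th powers, so they involve the same numbers with the same multiplicities. We may therefore separate these numbers according to their modulus.

By Lemma \ref{lem:stalk}(2), only the summands $A_\phi$ of $\Lambda_{i,w}\otimes Y$ contribute. On the part of their stalk coming from $H^{2e}(\mathcal{B})$, the eigenvalues of $q^n\varphi$ have modulus $q^{-s}$, with $s=w/2+\nu-a-e$. For $k=1$, the terms of modulus $q^{-s}$ on the right of \eqref{eq:powers} thus add up to $q^{-s}$ times the coefficient of $t^s$ in $\pi(\lambda(t)[Y])$. This proves \eqref{eq:pairing}.

For $x=1$ and $t=0$, the claim says that $\xi^2$ is a real multiple of $\xi$. Hence $\xi=\pm1$. By \eqref{eq:transition}, $\epsilon_M\sigma_M=\xi\langle R_{\phi_0},\rho_M\rangle$ is real, so $\epsilon_M=\pm1$. The same equation now gives
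\[
 \pi(e_M)=\epsilon_M\sigma_M\,t^{\nu-a}\Deg_{\rho_M}(t^{-1}).
\]
Taking $x=e_M$ in \eqref{eq:pairing}, we obtain \eqref{eq:degrees} with an extra factor $\epsilon_M$ on the left. Consequently the real polynomial $\Deg_{\rho_M}$ has leading coefficient $\epsilon_M\sigma_M$ and has no zero in $(1,\infty)$. Since it is positive at $q$, we have $\epsilon_M=1$.
\end{proof}

\subsection{The split case}

We now forget the Frobenius and consider
\[
 \lambda_0(t)=\sum_{i,w}(-1)^i[\Lambda_{i,w}]\,t^{w/2}\in\Gr(\cA)[t^{1/2}].
\]
Recall that the unipotent characters of the split groups, their degree polynomials and their multiplicities in the $R_\phi$ are parametrized independently of $q$.

\begin{corollary}
\label{cor:split}
For the split groups there is a bijection $M\mapsto\rho_M$ from $\Irr(\cA)$ to $\cU$ such that $\langle R_\phi,\rho_M\rangle=\tilde S_{A_\phi,M}$ and \eqref{eq:degrees} holds, where $\tilde S$ is the normalized $S$-matrix of $\cA$ and $\lambda$ is replaced by $\lambda_0$. Moreover
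\begin{equation}
\label{eq:fake}
 \lambda_0(t)\cdot\sum_{\phi\in\cF}t^{-a}\Feg_{\phi\otimes\sgn}(t)\,[A_\phi^*]=\prod_j(1-t^{d_j}).
\end{equation}
\end{corollary}

\begin{proof}
A fusion category has finitely many tensor autoequivalences up to isomorphism. We may thus choose $F$ split, together with a tensor isomorphism $F^*\simeq\id$. This identifies $\cM$ with $\cA$ and $\mathsf{K}$ with $\C\otimes\Gr(\cA)$. On $A_\phi$, this isomorphism differs from $\varphi_{A_\phi}$ by a scalar of modulus $1$. The scalar is real, because $\dim A_\phi$ is positive and $\langle R_\phi,\rho_E\rangle$ is real. Replacing $F$ by $F^2$, we may assume that it is $1$.

Let $P$ be the sum in \eqref{eq:fake}. Since $t^\nu\Feg_\phi(t^{-1})=\Feg_{\phi\otimes\sgn}(t)$, we have $\pi(x)=\tau(Px)$, and \eqref{eq:pairing} reads $P\lambda=\Pi$. Counting the numbers of a given modulus in \eqref{eq:powers}, instead of adding them, gives $P\lambda_0=\Pi$. This is \eqref{eq:fake}. As $P(0)=1$, it also follows that $\lambda=\lambda_0$.
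\end{proof}

Note that $\lambda_0$ only involves integral powers of $t$, and that $a$ is the smallest $b$-invariant in the family $\cF\otimes\sgn$.

\section{Nichols algebras and cuspidal families}
\label{sec:nichols}

\subsection{Reminders on Nichols algebras}

The Nichols algebra $\fB(V)=\bigoplus_j\fB^j(V)$ of an object $V$ is the image of the canonical morphism of Hopf algebras from the tensor algebra of $V$ to its tensor coalgebra \cite{AS}. Any connected graded Hopf algebra generated by its component $V$ of degree one maps onto $\fB(V)$. If $\fB(V)$ is finite, its top component is invertible.

The simple $D(\Gamma)$-modules are the $V_{g,\chi}$, where $g\in\Gamma$ and $\chi$ is an irreducible character of the centralizer of $g$. The twist of $V_{g,\chi}$ is $\chi(g)/\chi(1)$. If $\bc$ is not exceptional, we view the objects of $\cA^{\gr}$ as modules over $D(\Gamma\times\Z/2\Z)$, the second factor accounting for the sign rule.

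\begin{lemma}
\label{lem:abelian}
A finite dimensional connected graded Hopf algebra $B$ in the category of modules over the double of a finite abelian group is the Nichols algebra of its primitive part $P$.
\end{lemma}

\begin{proof}
Angiono \cite{Ang} proved that a finite dimensional complex pointed Hopf algebra with abelian group of group-likes is generated by its group-like and skew-primitive elements. Applied to the bosonizations, this shows that $B$ and $B^*$ are generated by their primitive elements. Hence $P\to B^+/(B^+)^2$ is bijective. The resulting projection $B\to P$ extends to a morphism of coalgebras from $B$ to the tensor coalgebra of $P$. It is injective on primitive elements, hence injective. Its composite with the surjection from the tensor algebra onto $B$ is the canonical morphism.
\end{proof}

\begin{lemma}
\label{lem:factor}
Let $V\subset\Lambda_{i,w}$ be a primitive subobject. Then $\Lambda\simeq\fB(V)\otimes Q$ as objects of $\cA^{\gr}$, for some $Q$.
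\end{lemma}

\begin{proof}
We recall the argument of Milnor and Moore \cite{MM}. Let $B'\subset B$ be connected graded Hopf algebras and $C=B/B'^+B$. A section of $B\to C$ gives a surjection $B'\otimes C\to B$. Compose it with the $B'$-linear morphism $B\to B\otimes C$ induced by $\Delta$. The result is triangular for the degree in $C$, with the inclusion on the diagonal, so it is injective. Thus $B\simeq B'\otimes C$.

Apply this to the Hopf subalgebra $\Lambda'\subset\Lambda$ generated by $V$, and then to the dual of the surjection $\Lambda'\to\fB(V)$.
\end{proof}

\begin{proposition}
\label{prop:criterion}
Let $V=\bigoplus_{\phi\in\cF}(A_\phi^*)^{\oplus m_\phi}$, placed in bidegree $(1,2)$, where $m_\phi$ is at most the coefficient of $t^{a+1}$ in $\Feg_{\phi\otimes\sgn}$. Then $\fB(V)$ is finite, and $\sum_j[\fB^j(V)]t^j$ divides $\lambda_0(-t)$ in $\Gr(\cA)[t]$. If $\fB^n(V)\neq0$, then $\Lambda\simeq\fB(V)$ as Hopf algebras.
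\end{proposition}

\begin{proof}
Since $d_j\geq2$ for all $j$, the coefficient of $t$ in \eqref{eq:fake} shows that $[\Lambda_{1,2}]-[\Lambda_{2,2}]-[V]$ is the class of an object. Hence $V$ embeds in $\Lambda_{1,2}$. It is primitive, because $\Lambda$ is connected for the first grading. Lemma \ref{lem:factor} gives the first two assertions.

The component $\fB^j(V)$ has bidegree $(j,2j)$. If $\fB^n(V)\neq0$, then the bound $i\leq n$ of Theorem \ref{thm:hopf} forces $Q$ to lie in bidegrees $(0,w)$, and the last assertion of that theorem gives $Q=E$. So the inclusion $\Lambda'\subset\Lambda$ and the surjection $\Lambda'\to\fB(V)$ are isomorphisms.
\end{proof}

\subsection{The Fomin--Kirillov algebras and the groups $G_2$, $F_4$, $E_8$}

Let $U_m$ be the $D(\fS_m)$-module spanned by vectors $x_{ij}=-x_{ji}$ of degree $(i\,j)$, on which $\fS_m$ acts by permuting the indices. The Fomin--Kirillov algebra $\mathcal{E}_m$ is the algebra defined by the quadratic relations of $\fB(U_m)$. It is known that $\mathcal{E}_m=\fB(U_m)$ for $m\leq5$ \cite{MS,Gra}, but the proof below does not use this. We write $[k]=1+t+\dots+t^{k-1}$ and
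\[
 H_3=[2]^2[3],\qquad H_4=[2]^2[3]^2[4]^2,\qquad H_5=[4]^4[5]^2[6]^4.
\]

We need the following data from \cite[Sections 13.8 and 13.9]{Car} on the big families of $G_2$, $F_4$ and $E_8$. Here $\rho$ is the special character, $\phi$ is the character labelled by a transposition and the trivial character of its centralizer, and $\Phi_k$ is the $k$-th cyclotomic polynomial in $q$.
\[
\begin{array}{c|c|c|c|c|c}
W&\Gamma&a&n&\phi&q^a|G^F|_{p'}\big/|\Gamma|\rho(1)\\ \hline
G_2&\fS_3&1&4&\phi_{2,2}&\Phi_1^2\Phi_6\\
F_4&\fS_4&4&12&\phi_{16,5}&\Phi_1^4\Phi_4^2\Phi_6^2\\
E_8&\fS_5&16&40&\phi_{7168,17}&\Phi_1^8\Phi_3^4\Phi_4^4\Phi_6^4\Phi_{10}^2
\end{array}
\]
The last column is $H_m(-q)$, a palindromic polynomial of degree $n$. In each case $\phi\otimes\sgn=\phi$, and $\phi$ has $b$-invariant $a+1$. Finally, the cuspidal character $\rho'=E_8[\zeta_5]$ satisfies
\begin{equation}
\label{eq:cuspidal}
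 q^{16}|G^F|_{p'}\big/5\rho'(1)=\Phi_5^2\Phi_{10}^2\Phi_{15}\Phi_{20}\Phi_{30}=(\Phi_5^2\Phi_{10}\Phi_{15})(q^2).
\end{equation}

\begin{theorem}
\label{thm:FK}
Let $\bc$ be the cell of the big family of $G_2$, $F_4$ or $E_8$, and let $m=3$, $4$ or $5$ accordingly. For a suitable braided equivalence between $\cA$ and the category of $D(\fS_m)$-modules, $\Lambda$ is isomorphic to $\fB(U_m)$ as a graded braided Hopf algebra. Its Hilbert series is $H_m$. In particular $\dim\fB(U_5)=8294400$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:criterion} to $V=A_\phi^*$, and we start by identifying this object.

By Corollary \ref{cor:split}, the degree of $\rho_E$ has leading coefficient $1/m!$. So Lusztig's label of $\rho_E$ is $(1,1)$ or $(1,\sgn)$. Moreover $\langle R_\phi,\rho_E\rangle=\dim A_\phi/m!$ is positive. Hence $\rho_E$ is the special character and $\dim V=\binom m2$. Since $s_E$ is the dimension, \eqref{eq:degrees} gives
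\begin{equation}
\label{eq:dim}
 \dim\lambda_0(-t)=H_m(t).
\end{equation}

By Lemma \ref{lem:stalk}(3), $V$ has twist $1$. Let $s$ be a transposition, with centralizer $\langle s\rangle\times\fS_{m-2}$. The simple modules of dimension $\binom m2$ and twist $1$ are $V_{s,1}$, $V_{s,1\boxtimes\sgn}$ and, if $m=4$, the module $V_{g,1}$ with $g$ a $4$-cycle. We claim that they are conjugate under braided autoequivalences.

For $m\geq4$, twisting by the cocycle of a Schur cover of $\fS_m$ exchanges the first two, since disjoint transpositions lift to anticommuting elements (compare \cite{Ven}). For the third, write $\fS_4=K\rtimes\fS_3$ with $K$ the Klein group, and let $1\neq x\in K$. The Fourier transform along $K$ is a braided autoequivalence (see \cite{NR}), and it sends $V_{x,1}$ to the reflection representation. We have $s_M([V_{x,1}])=1$ for $M=V_{g,1}$, since $g$ commutes with exactly one non-trivial element of $K$. The image of $V_{g,1}$ is therefore supported on a class where the reflection character equals $1$, which is the class of transpositions. This proves the claim.

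With the sign rule of $\cA^{\gr}$, the braided vector space $V_{s,1\boxtimes\sgn}$ is $U_m$. It thus remains to show that $\fB(V)$ has Hilbert series $H_m$, and for this we may take $V=V_{s,1}$. Its braiding, with the sign rule, is $c(v_s\otimes v_{s'})=-v_{ss's}\otimes v_s$.

The component $\fB^2(V)$ is the image of $1+c$. This operator kills the vectors $v_s\otimes v_s$. It has rank $1$ on the plane attached to two disjoint transpositions. Each subset of three letters gives two blocks of dimension $3$, on which $c$ is cyclic with $c^3=-1$, so that $1+c$ has rank $2$ on each. Hence
\[
 \dim\fB^2(V)=3\tbinom m4+4\tbinom m3,
\]
which is $4$, $19$ or $55$. These are the coefficients of $t^2$ in $H_m$.

By Proposition \ref{prop:criterion} and \eqref{eq:dim}, the Hilbert series of $\fB(V)$ is $H_m/f$, with $f\in\Z[t]$ and $f\equiv1\bmod t^3$. Write $f=\prod_{k=2}^6\Phi_k(t)^{e_k}$. The sum of the roots of $f$ and the sum of their squares vanish, that is
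\[
 -e_2-e_3-e_5+e_6=0\qquad\text{and}\qquad e_2-e_3-2e_4-e_5-e_6=0.
\]
Adding these equations gives $e_3=e_4=e_5=0$, and then $f=(1+t^3)^{e_6}$. For $m\leq4$, the polynomial $\Phi_6$ does not divide $H_m$, so $f=1$.

For $m=5$ we have $e_6\leq4$, and the top degree of $\fB(V)$ is $40-3e_6$. Let $M$ be such that $\rho_M=E_8[\zeta_5]$. Then $\sigma_M=1/5$ and $\dim M=24$, so $M=V_{g,\chi}$ with $g$ a $5$-cycle. Up to replacing $\chi$ by its inverse, we have
\[
 s_M([\fB^j(V)])=\sum_{k=0}^4\chi(g^k)\tr\bigl(g,\fB^j(V)_{g^k}\bigr).
\]
This vanishes for odd $j$, since $\fB^j(V)$ is then supported on odd permutations. As $\fB(V)$ is defined over $\Q$, the traces are rational and do not change when the acting element $g$ is replaced by another generator of $\langle g\rangle$. Since these generators are conjugate, the four traces with $k\neq0$ are equal. The sum is therefore rational.

So $\sum_js_M([\fB^j(V)])t^j$ lies in $\Q[t^2]$. It has degree $40-3e_6$, because the top component is invertible. By Proposition \ref{prop:criterion}, \eqref{eq:degrees} and \eqref{eq:cuspidal}, it divides $(\Phi_5^2\Phi_{10}\Phi_{15})(t^2)$. The polynomials $\Phi_5$, $\Phi_{10}$ and $\Phi_{15}$ are irreducible over $\Q$, of degrees $4$, $4$ and $8$. Hence $8$ divides $40-3e_6$, which forces $e_6=0$.

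In all three cases $\fB(V)$ has Hilbert series $H_m$, of degree $n$, and Proposition \ref{prop:criterion} gives $\Lambda\simeq\fB(V)$.
\end{proof}

\begin{remark}
Equation \eqref{eq:fake} now expresses the whole graded class of $\Lambda$ in terms of fake degrees. Moreover, for $M=V_{g,1}$ the character $s_M$ is the trace of $g$. Up to normalization, the graded traces on $\fB(U_m)$ are thus quotients of the order polynomial by unipotent degrees. Factorizations of such traces were studied by Lentner and Lochmann \cite{LL}.
\end{remark}

\subsection{The other cuspidal families}

Besides the three families above, there is exactly one cuspidal family in each of the Weyl groups $B_{k^2+k}$ ($k\geq1$), $D_{k^2}$ ($k\geq2$), $E_6$ and $E_7$, and there are no others \cite[8.1]{Lus84}. They are stable under tensorization by $\sgn$.

Let $\mathfrak{u}_h$ be a Nichols algebra of diagonal type on $h$ generators with $q_{ii}=-1$, with $q_{ij}q_{ji}=-1$ for $|i-j|=1$, and with $q_{ij}q_{ji}=1$ otherwise. Up to a twist, it is the positive part of the small quantum group of type $A_h$ at a fourth root of unity. Its Hilbert series is $\prod_\beta(1+t^{\operatorname{ht}\beta})$, where $\beta$ runs over the positive roots of $A_h$ \cite{AA}. Its top degree is $\binom{h+2}3$.

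Let $s$ and $g$ be elements of orders $2$ and $3$ in $\fS_3$, and let $\mathfrak{h}$ be the Nichols algebra of $V_{s,1}\oplus V_{g,1}$, placed in odd degree. By Heckenberger and Vendramin \cite[Section 1]{HV}, it has dimension $2304$ and Hilbert series $(1+t)^2(1+t^3)^2H_3(t)H_3(t^2)$. Its top degree is $20$.

\begin{theorem}
\label{thm:cuspidal}
For the cuspidal families of $B_{k^2+k}$, $D_{k^2}$ and $E_6$, the Hopf algebra $\Lambda$ is $\mathfrak{u}_{2k}$, $\mathfrak{u}_{2k-1}$ and $\mathfrak{h}$ respectively. For that of $E_7$, it is an exterior algebra on seven generators.
\end{theorem}

\begin{proof}
\emph{Types $B$ and $D$.} Set $h=2k$ or $h=2k-1$ respectively. We use the description by symbols of \cite[Chapter 4]{Lus84}. The family consists of the symbols in which each element of $Z=\{0,\dots,h\}$ occurs once, and the formula for $a$ gives
\[
 n=h^2+(h-2)^2+\dots=\tbinom{h+2}3.
\]
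The special symbol has the even entries in one row and the odd entries in the other. Moving the elements of a subset $X\subset Z$ of even cardinality to the other row gives the symbol of a unipotent character $\rho^X$. In type $D$ we identify $X$ with its complement. If $X$ has as many even as odd elements, this is also the symbol of a character $\phi_X\in\cF$, and
\[
 \langle R_{\phi_X},\rho^Y\rangle=(-1)^{|X\cap Y|}/|\Gamma|.
\]
The simple objects of $\cA$ are invertible and self-dual. By Corollary \ref{cor:split}, $s_M([A_{\phi_X}])=(-1)^{|X\cap Y|}$ if $\rho_M=\rho^Y$. Hence $X\mapsto A_{\phi_X}$ extends to an isomorphism from the group of these subsets, under symmetric difference, onto the group of simple objects.

Put $X_i=\{i-1,i\}$ for $1\leq i\leq h$. Tensorization by $\sgn$ acts on $Z$ by $z\mapsto h-z$, so it permutes the $\phi_{X_i}$. If $z_0,\dots,z_h$ lists the entries of the two rows alternately, the $b$-invariant is $\sum_j(h-j)z_j$ plus a constant; in type $D$ one takes the minimum over the two orders of the rows. It follows that $\phi_{X_i}$ has $b$-invariant $a+1$. These characters are distinct, except in $D_4$. There $\phi_{X_1}=\phi_{X_3}$ is the exterior square of the reflection representation, whose fake degree starts with $2t^4$. So Proposition \ref{prop:criterion} applies to $V=\bigoplus_iA_{\phi_{X_i}}$.

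Let $\beta_{ij}=\pm1$ be the double braiding of the summands $i$ and $j$. By Lemma \ref{lem:stalk}(3), the twist is trivial on the objects attached to $X_i$, to $X_i\cup X_j$ for $|i-j|\geq2$, and to $\{i-1,i+2\}$. The last set is the symmetric difference of $X_i$, $X_{i+1}$ and $X_{i+2}$. Therefore $\beta_{ij}=1$ for $|i-j|\geq2$, and $\beta_{i,i+1}$ does not depend on $i$. Since the summands generate the non-degenerate category $\cA$, we have $\beta_{i,i+1}=-1$. With the sign rule, the self-braidings are $-1$. Thus $\fB(V)=\mathfrak{u}_h$ has top degree $n$, and $\Lambda\simeq\fB(V)$.

\emph{Type $E_6$.} Here $\Gamma=\fS_3$, $a=7$ and $n=20$. The characters $\phi_{60,8}$ and $\phi_{90,8}$ are fixed by $\sgn$ and have $b$-invariant $a+1$. As in the proof of Theorem \ref{thm:FK}, $\rho_E$ is the special character, so the corresponding objects have dimensions $3$ and $2$. They have twist $1$. The first is then $V_{s,1}$. The second is $V_{g,1}$ or the reflection representation, and these two are exchanged by the Fourier transform along $\langle g\rangle$. Proposition \ref{prop:criterion} gives $\Lambda\simeq\mathfrak{h}$.

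\emph{Type $E_7$.} The cell is exceptional, and all simple objects have dimension $1$. The sum of the fake degrees of $\phi_{512,11}$ and $\phi_{512,12}$ is twice their common generic degree. By \eqref{eq:fake} and \cite[Section 13.8]{Car},
\[
 \dim\lambda_0(t)=(1-t)^2(1-t^3)^2(1-t^5)(1-t^7)(1-t^9).
\]
Suppose that $\Lambda_{i,w}$ contains a simple object $Y$ with self-braiding $\pm\sqrt{-1}$, and take $i$ minimal. The two other simple objects form a tensor subcategory $\Rep(\Z/2\Z)$, so $Y$ is primitive by minimality. We have $\fB(Y)=\bigoplus_{j<4}Y^{\otimes j}$, and Lemma \ref{lem:factor} shows that $1+t^w$ divides $\dim\lambda_0(t)$. This is impossible, since all roots of $\dim\lambda_0$ have odd order.

Hence $\Lambda$ lies in $\Rep(\Z/2\Z)$, and by Lemma \ref{lem:abelian} it is the Nichols algebra of a super vector space. Being finite, it is an exterior algebra on odd generators. Their number is the order of vanishing of $\dim\lambda_0$ at $t=1$, which is seven.
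\end{proof}

\begin{corollary}
The Hopf algebra $\Lambda$ is a Nichols algebra for every two-sided cell, except possibly for eight cells of $E_7$ and $E_8$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:abelian} covers the non-exceptional cells with $\Gamma$ abelian, and Theorems \ref{thm:FK} and \ref{thm:cuspidal} cover the cuspidal families. There remain the six cells of $E_7$ and $E_8$ with $\Gamma=\fS_3$ and the two exceptional cells of $E_8$.
\end{proof}

\begin{remark}
We expect these eight cells to give Nichols algebras too. We also expect a similar structure beyond Weyl groups, where \eqref{eq:fake} prescribes the Euler characteristic. For the dihedral groups, the natural candidate is the Nichols algebra of the object $V_2\boxtimes V_2$ of the category of \cite[Section 3]{Lac19}, placed in odd degree. We do not prove these statements here.
\end{remark}

\begin{thebibliography}{AAHLRV}

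\bibitem[Ada]{Ada} J.~F. Adams, \emph{Lectures on generalised cohomology}, Lecture Notes in Math. 99, Springer, 1969, 1--138.

\bibitem[AA]{AA} N. Andruskiewitsch and I. Angiono, \emph{On finite dimensional Nichols algebras of diagonal type}, Bull. Math. Sci. 7 (2017).

\bibitem[AAHLRV]{AAHLRV} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher and L. Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{Pointed Hopf algebras}, in New directions in Hopf algebras, MSRI Publ. 43, 2002.

\bibitem[Ang]{Ang} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. 683 (2013).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BFO09]{BFO09} R. Bezrukavnikov, M. Finkelberg and V. Ostrik, \emph{On tensor categories attached to cells in affine Weyl groups, III}, Israel J. Math. 170 (2009).

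\bibitem[BFO12]{BFO12} R. Bezrukavnikov, M. Finkelberg and V. Ostrik, \emph{Character $D$-modules via Drinfeld center of Harish-Chandra bimodules}, Invent. Math. 188 (2012).

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{An asymptotic cell category for cyclic groups}, J. Algebra 558 (2020).

\bibitem[Car]{Car} R.~W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[Cha]{Cha} K. Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, preprint, 2023.

\bibitem[Des]{Des} T. Deshpande, \emph{Modular categories, crossed S-matrices and Shintani descent}, Int. Math. Res. Not. (2017), arXiv:1506.03243.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[FK]{FK} S. Fomin and A.~N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Progr. Math. 172, Birkh\"auser, 1999, 147--182.

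\bibitem[Gra]{Gra} M. Gra\~na, \emph{Zoo of finite dimensional Nichols algebras of non-abelian group type}, \url{https://mate.dm.uba.ar/~matiasg/zoo.html}.

\bibitem[HV]{HV} I. Heckenberger and L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Lac18]{Lac18} A. Lacabanne, \emph{Drinfeld double of quantum groups, tilting modules and $\Z$-modular data associated to complex reflection groups}, arXiv:1807.00770.

\bibitem[Lac19]{Lac19} A. Lacabanne, \emph{Crossed $S$-matrices and Fourier matrices for Coxeter groups with automorphism}, arXiv:1902.07021.

\bibitem[LL]{LL} S. Lentner and A. Lochmann, \emph{Factorization of graded traces on Nichols algebras}, Axioms 6 (2017).

\bibitem[Lus84]{Lus84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, 1984.

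\bibitem[Lus85]{LusCS} G. Lusztig, \emph{Character sheaves I--V}, Adv. Math. 56, 57, 59, 61 (1985--1986).

\bibitem[Lus03]{Lus03} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monogr. Ser. 18, 2003.

\bibitem[Lus12]{Lus12} G. Lusztig, \emph{On the cleanness of cuspidal character sheaves}, Mosc. Math. J. 12 (2012).

\bibitem[Lus15]{Lus15} G. Lusztig, \emph{Truncated convolution of character sheaves}, Bull. Inst. Math. Acad. Sin. (N.S.) 10 (2015), 1--72.

\bibitem[MS]{MS} A. Milinski and H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. 267 (2000).

\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[NR]{NR} D. Nikshych and B. Riepel, \emph{Categorical Lagrangian Grassmannians and Brauer--Picard groups of pointed fusion categories}, J. Algebra 411 (2014).

\bibitem[Ost]{Ost} V. Ostrik, \emph{Tensor categories attached to exceptional cells in Weyl groups}, Int. Math. Res. Not. (2014).

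\bibitem[Sho]{Sho} T. Shoji, \emph{Character sheaves and almost characters of reductive groups, I and II}, Adv. Math. 111 (1995).

\bibitem[Ven]{Ven} L. Vendramin, \emph{Nichols algebras associated to the transpositions of the symmetric group are twist-equivalent}, Proc. Amer. Math. Soc. 140 (2012).

\end{thebibliography}

\end{document}
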